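\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Prescribing the distribution of Newton slopes\\ on the Torelli locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p$. How freely can one choose the Newton slopes of a smooth curve of large genus in characteristic $p$? We construct curves of every genus whose slopes follow a distribution given in advance. Its density on $(0,1)$ may be any symmetric function close enough to a constant $t$, the remaining mass lying at $0$ and $1$. Every $t<1/2$ is allowed, and so is every $t<1$ for all $p$ with at most two exceptions. We also show that every symmetric Newton polygon of genus $g$ and $p$-rank at least $g-cg/(\log g)^2$ is within $O(g^{3/5})$ of the Newton polygon of a smooth curve. Finally, we find curves of every genus whose Newton polygons are within $O(\sqrt g\log g)$ of $y=x^2/4g$. This answers a question of Kramer-Miller, and it implies that almost every symmetric Newton polygon of genus $g$ is within $o(g)$ of that of a curve. The proofs use cyclic covers whose branching is chosen by Fourier analysis on $\Z_\ell$.
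\end{abstract}

\section{Introduction}

Fix a prime $p$ and an algebraic closure $k$ of $\mathbb F_p$. Curves are smooth, projective and connected, and are defined over $k$ unless we say otherwise. How much freedom is there in the Newton polygon $NP(C)$ of a curve $C$ of large genus? Oort proposed that there is a great deal.

\begin{conjecture}[{\cite[Conjecture 8.5.7]{Oort}}]\label{conj}
If two multisets of slopes occur for curves, then their disjoint union occurs for a curve.
\end{conjecture}

\noindent A dimension count points the other way. If a polygon of genus $g$ has distance $\gg g$ from the ordinary polygon, its stratum in $\mathcal A_g$ has codimension $\gg g^2$, while the Torelli locus has dimension $3g-3$. Kramer-Miller \cite{KM} raised the problem of understanding polygons at this scale. Following him, we call a sequence $\{C_g\}$ with one curve of each genus a \emph{full family}, and we write $sNP(C_g)$ for the function $x\mapsto NP(C_g)(gx)/g$ on $[0,2]$.

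\begin{question}[{see \cite[Question 1.3]{KM}}]\label{q:all}
Which functions are limits of $sNP(C_g)$ along a full family?
\end{question}

\begin{question}[{\cite[Question 5.2]{KM}}]\label{q:par}
Is the parabola $x^2/4$ such a limit?
\end{question}

\noindent We answer Question \ref{q:par} affirmatively. For Question \ref{q:all}, we show that an open set of slope densities occurs.

\subsection{Earlier work}
Supersingular curves of every genus exist in characteristic $2$ \cite{vv}. Li, Mantovan, Pries and Tang \cite{LMPT} obtained infinite sequences of unlikely polygons by clutching tame cyclic covers. Using $\Z/p\Z$-covers with $p$ odd, Kramer-Miller \cite{KM} found full families with slopes $0,\frac1d,\dots,\frac{d-1}d,1$ when $p\equiv1\bmod d$, and a full family that is asymptotically on or above the parabola. Further cases of Conjecture \ref{conj} are due to Pries \cite{Pries} and Schmidt \cite{Schmidt}; see \cite{Survey} for a survey. Slopes equidistribute in many $\Z_p$-towers \cite{DWX,KZ,KMU}, so the parabola was known to be a limit along sparse sequences of genera.

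These constructions begin with a particular kind of cover and then determine its slopes. We begin with the slopes and solve for the cover. For this we need the generic Newton polygon of a tame cyclic cover. Bouw \cite{Bouw} studied its $p$-rank. Lin, Mantovan and Singhal \cite{LMS} showed that it is the $\mu$-ordinary polygon for covers of $\mathbb P^1$ with at most five branch points and $p$ large, and Blache \cite{Blache} proved this for all abelian covers of $\mathbb P^1$ of degree prime to $p$.

\subsection{Cyclic covers with a prescribed slope distribution}
Call a measure on $[0,1]$ \emph{symmetric} if it is invariant under $s\mapsto1-s$. A symmetric probability measure $\nu$ is a \emph{limit law} if the slopes of some full family become equidistributed with respect to $\nu$. Question \ref{q:all} asks for the set of limit laws.

\begin{theorem}\label{thm:open}
Let $0<\alpha\le1$ and $0\le t_0<1$. If $t_0\ge\frac12$, assume that $p$ is a primitive root modulo infinitely many primes. There is a constant $c=c(p,\alpha,t_0)>0$ with the following property. Let $\nu$ be a symmetric probability measure on $[0,1]$ such that, for some $t\in[0,t_0]$,
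\begin{equation}\label{eq:holder}
\bigl|\nu(I)-t|I|\bigr|\le c|I|^\alpha\qquad\text{for all intervals }I\subset(0,1).
\end{equation}
Then $\nu$ is a limit law.
\end{theorem}

\noindent By a theorem of Heath-Brown \cite{HB}, the hypothesis on primitive roots holds for all primes $p$ with at most two exceptions. According to the recent preprint \cite{OAI}, on which nothing below depends, there are no exceptions.

With $\alpha=1$, the theorem covers every symmetric density $\rho\geq0$ on $(0,1)$ with $\|\rho-t\|_\infty\le c$, the remaining mass being divided between $0$ and $1$. For $t$ near $1$, the $p$-rank of the curves is a small fraction of the genus. With $t=0$, the theorem shows that every symmetric measure with H\"older continuous distribution function governs the slopes in $(0,1)$ of some full family, in which these slopes form a positive proportion of all slopes. The Cantor measure is an example. The measures satisfying \eqref{eq:holder} for some $t\le t_0$ form a convex set, so the asymptotic form of Conjecture \ref{conj} holds among them.

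\subsection{Cyclic covers close to a prescribed polygon}
The next result makes no assumption on the regularity of the polygon or on the denominators of its slopes.

\begin{theorem}\label{thm:approx}
There is a constant $c=c(p)>0$ with the following property. For every symmetric Newton polygon $\xi$ of genus $g$ and $p$-rank $g-r$, with $r\ge1$, there is a curve $C$ of genus $g$ such that
\[
\|NP(C)-\xi\|_\infty\ll_p r^{3/5}+r\exp\bigl(-c\sqrt{g/r}\bigr).
\]
In particular, the distance is $O_p(r^{3/5})$ whenever $r\le c^2g/(\log g)^2$.
\end{theorem}

\noindent In this range $\xi$ may have distance $r/2$ from the ordinary polygon, and its stratum may have codimension of order $g^2/(\log g)^4$.

\begin{theorem}\label{thm:par}
For every $g\ge2$ there is a curve $C_g$ of genus $g$ such that
\[
\max_{0\le x\le 2g}\Bigl|NP(C_g)(x)-\frac{x^2}{4g}\Bigr|\ll_p\sqrt g\,\log g.
\]
\end{theorem}

\noindent The parabola is also the shape of a typical convex lattice path, by work of B\'ar\'any, Sinai and Vershik \cite{Barany,Sinai,Vershik}. This leads to the following consequence.

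\begin{corollary}\label{cor:typical}
Let $\varepsilon>0$. Among the symmetric Newton polygons of genus $g$, the proportion that lie within $\varepsilon g$ of the Newton polygon of a curve tends to $1$ as $g\to\infty$.
\end{corollary}

\noindent These are approximation theorems. They do not realize a given polygon exactly, and they leave open both Conjecture \ref{conj} and the full determination of the limit laws.

\subsection{Method of proof}
Fix an odd prime $\ell\ne p$. The signature of a cyclic cover of degree $\ell^j$ is, after centering, a sum of sawtooth functions on $\Z/\ell^j\Z$, one for each branch point. The slopes of the generic cover are read off by sorting the signature along the orbits of multiplication by $p$ (\S\ref{s:covers}). We therefore need a function with prescribed sorted values that is a short sum of sawtooth functions. We get one by composing the desired distribution function with a map $\Z_\ell^\times\to[0,1]$ that reads $\ell$-adic digits as real digits (\S\ref{s:saw}). This map is uniformly distributed on every orbit, and $\ell$-adic continuity keeps the Fourier expansion short. The classical lower bound for $L(1,\chi)$ then converts sines into sawtooth functions at a logarithmic cost. The theorems follow in \S\ref{s:slow} and \S\ref{s:fast} from different choices of the degree.

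\section{Newton polygons and slope measures}

\subsection{Conventions}
A \emph{symmetric Newton polygon of genus $g$} is a convex piecewise linear function $\xi$ on $[0,2g]$ with $\xi(0)=0$ and integral break points, whose slopes $\lambda_1\le\dots\le\lambda_{2g}$ lie in $[0,1]$ and satisfy $\lambda_i+\lambda_{2g+1-i}=1$. Its \emph{$p$-rank} is the number of slopes equal to $0$.

Let $\mu$ be a symmetric measure on $[0,1]$ of total mass $2w$. Put
\[
P_\mu(x)=\max_{0\le s\le1}\Bigl(sx-\int_0^s\mu([0,y])\,dy\Bigr),\qquad
M_\mu(s)=\frac{\mu([0,s))-\mu((s,1])}2
\]
for $0\le x\le 2w$ and $0<s<1$, and extend $M_\mu$ to $s=0,1$ by one-sided limits. The function $M_\mu$ is nondecreasing, has total variation $\mu((0,1))$, and satisfies $M_\mu(1-s)=-M_\mu(s)$. Almost everywhere it equals $\mu([0,s])-w$. Hence, for two measures of the same mass,
\begin{equation}\label{eq:compare}
\|P_\mu-P_{\mu'}\|_\infty\le\|M_\mu-M_{\mu'}\|_1 .
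\end{equation}

For $\mu=\sum_i\delta_{\lambda_i}$, the integral above is $\sum_i(s-\lambda_i)_+$, the Legendre transform of $\xi$, and so $P_\mu=\xi$. We then write $M_\xi$ for $M_\mu$, and $M_C$ when $\xi=NP(C)$. If $\mu$ is $2g$ times Lebesgue measure, then $P_\mu(x)=x^2/4g$ and $M_\mu(s)=2g(s-\frac12)$.

\subsection{Limit laws and unlikely intersections}
Let $\nu$ be a symmetric probability measure, and suppose that a full family satisfies $M_{C_g}/2g\to M_\nu$ in $L^1$. Convergence of distribution functions in $L^1$ implies weak convergence, so $\nu$ is a limit law. By \eqref{eq:compare}, $sNP(C_g)$ converges uniformly to $P_{2\nu}$.

If $\nu((0,1))>0$, then $P_{2\nu}(1)>0$. In that case $C_g$ gives an unlikely intersection of the Torelli locus with a Newton stratum for all large $g$, by \cite[\S2.4]{KM}.

\section{$\Z/\ell^j\Z$-covers of curves}\label{s:covers}

From now on $\ell\neq p$ is an odd prime, and implied constants may depend on $p$ and $\ell$. We always write $m=\ell^j$ with $j\ge1$.

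Let $\langle x\rangle$ be the fractional part of $x$. Put $\saw x=\langle x\rangle-\frac12$ for $x\notin\Z$ and $\saw x=0$ for $x\in\Z$. Let $A_j=\ell^{-j}\Z/\Z$ and $A=\bigcup_jA_j$. For $a\in A$ define
\[
\sigma_a:\Z_\ell\to\R,\qquad \sigma_a(\theta)=\saw{a\theta}.
\]
These functions are odd, and $\sigma_{-a}=-\sigma_a$.

\begin{definition}
An \emph{expansion} of $\varphi:\Z_\ell\to\R$ is an identity $\varphi=\sum_{a\in A}c_a\sigma_a$ with real coefficients and finite \emph{length} $\sum|c_a|$. It has \emph{level $j$} if $c_a=0$ for $a\notin A_j$.
\end{definition}

Let $\Gamma$ be the closure of $p^\Z$ in $\Z_\ell^\times$. It is open, and we fix $\kappa\ge1$ with $1+\ell^\kappa\Z_\ell\subset\Gamma$. Give $\Gamma$ and $\Z_\ell$ their Haar probability measures. For a bounded Borel function $\varphi$ on $\Z_\ell$, let $Q_\theta\varphi$ be the nondecreasing function on $(0,1)$ having the same distribution as $\gamma\mapsto\varphi(\gamma\theta)$ on $\Gamma$. Set
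\[
T\varphi=\int_{\Z_\ell}Q_\theta\varphi\,d\theta .
\]
Then $T(c\varphi)=cT\varphi$ for $c\ge0$. Since increasing rearrangement does not increase $L^1$ distances,
\begin{equation}\label{eq:contract}
\|T\varphi-T\psi\|_1\le\int_{\Z_\ell}\int_\Gamma|\varphi(\gamma\theta)-\psi(\gamma\theta)|\,d\gamma\,d\theta=\|\varphi-\psi\|_1 .
\end{equation}

\subsection{The slopes of a generic cover}
The next proposition expresses the fact that a generic cover is $\mu$-ordinary in the sense of \cite{Moonen}. For covers of $\mathbb P^1$ this is Blache's theorem \cite{Blache}. To reach every genus we need other base curves, so we include a proof. It uses the operations that define the canonical filtration of \cite{OortEO}.

\begin{proposition}\label{prop:generic}
Let $h\ge1$, and let $a_1,\dots,a_N\in A_j$ be nonzero elements with sum zero, one of which has order $m$. Put $\varphi=\sum_i\sigma_{a_i}$, and define $g$ by
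\begin{equation}\label{eq:RH}
g-1=m(h-1)+\frac12\sum_i\Bigl(m-\frac m{\operatorname{ord}a_i}\Bigr).
\end{equation}
There is a curve $C$ of genus $g$ with $M_C=mT\varphi$ almost everywhere.
\end{proposition}

\begin{proof}
\emph{The family.} Choose a curve $X$ of genus $h$ and distinct points $P_1,\dots,P_N$ on it. Since $\operatorname{Pic}^0(X)$ is divisible, there is a function $z$ on $X$ whose divisor is congruent to $\sum m\langle a_i\rangle P_i$ modulo $m$. The cover $C_0:y^m=z$ is connected, has group $G=\mu_m(k)$, and has genus $g\ge2$.

For $\theta\in\Z/m\Z$, a subscript $\theta$ denotes the eigenspace on which $G$ acts as it does on $y^\theta$. The $\theta$-part of the direct image of $\mathcal O_{C_0}$ is a line bundle of degree $-\sum\langle a_i\theta\rangle$, which is negative for $\theta\ne0$. So $e(\theta)=\dim H^1(C_0,\mathcal O)_\theta$ equals $h-1+\sum\langle a_i\theta\rangle$ for $\theta\ne0$, and $e(0)=h$. The number $R(\theta)=e(\theta)+e(-\theta)$ depends only on the order of $\theta$, and
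\begin{equation}\label{eq:CW}
e(\theta)-\tfrac12R(\theta)=\varphi(\theta).
\end{equation}

As $p\nmid m$, the equivariant deformations of $C_0$ are unobstructed, with tangent space $H^1(C_0,T_{C_0})^G$. Thus $C_0$ belongs to a family of curves with $G$-action, over a smooth connected $k$-variety $S$, whose Kodaira--Spencer map $\mathrm{KS}$ is onto the $G$-invariants (see \cite{BR}). Let $Y$ be the fibre over $K=k(S)$. Put $D=H^1_{\rm dR}(Y/K)$ and $\omega=H^0(Y,\Omega^1)$, and let $\nabla$ be the Gauss--Manin connection. Then $\dim D_\theta=R(\theta)$, and $\omega_\theta$ has codimension $e(\theta)$ in $D_\theta$. Call a subspace $W\subset D_\theta$ \emph{transverse} if $W\cap\omega_\theta=0$ or $W+\omega_\theta=D_\theta$.

\smallskip
\emph{Every $\nabla$-stable subspace $W\subset D_\theta$ is transverse.} The cup product pairs $D_\theta$ perfectly with $D_{-\theta}$, and $\omega_\theta^\perp=\omega_{-\theta}$. If $W$ is not transverse, there are nonzero forms $\eta\in W\cap\omega_\theta$ and $\eta'\in W^\perp\cap\omega_{-\theta}$. For every $k$-derivation $\partial$ of $K$, \cite[1.4.1.7]{Katz72} gives
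\[
0=\langle\nabla_\partial\eta,\eta'\rangle=\pm\langle \mathrm{KS}(\partial),\eta\eta'\rangle,
\]
where the last pairing is Serre duality. Now $\eta\eta'$ is a nonzero $G$-invariant quadratic differential, and Serre duality is perfect on invariants. This contradicts the surjectivity of $\mathrm{KS}$.

\smallskip
\emph{The slopes.} Let $O$ be an orbit of multiplication by $p$ on $\Z/m\Z$, of size $n$. Let $\theta\in O$, write $R=R(\theta)$ and $e=e(\theta)$, and fix $1\le d\le R$. Frobenius and Verschiebung on the Jacobian give horizontal maps $F:D^{(p)}\to D$ and $V:D\to D^{(p)}$. For a transverse $W\subset D_\theta$ of dimension $d$, define
\[
W'=\begin{cases}F(W^{(p)})&\text{if }d\le e,\\ \{x\in D_{p\theta}:Vx\in W^{(p)}\}&\text{if }d>e.\end{cases}
\]
The space $W^{(p)}$ is spanned by horizontal vectors. So $W'\subset D_{p\theta}$ is $\nabla$-stable, and hence transverse.

Let $\Lambda=\bigoplus\Lambda_\theta$ be the first crystalline cohomology of $Y_{\overline K}$, with its semilinear operators $F$ and $V$, so that $\Lambda/p\Lambda=D\otimes\overline K$. By transversality, $\Lambda_\theta$ has a basis $x_1,\dots,x_R$ whose first $d$ members span $W$ modulo $p$ and whose last $R-e$ members span $\omega_\theta$ modulo $p$. The lattice $V\Lambda_{p\theta}$ has basis $px_1,\dots,px_e,x_{e+1},\dots,x_R$. Applying $V^{-1}$ gives a basis $y_1,\dots,y_R$ of $\Lambda_{p\theta}$ with
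\[
Fx_i=y_i\quad(i\le e),\qquad Fx_i=py_i\quad(i>e).
\]
In both cases of the definition, $W'$ is spanned by $y_1,\dots,y_d$ modulo $p$. So $W'$ has dimension $d$. Moreover
\[
p^{-(d-e)_+}{\textstyle\bigwedge^d}F:\ {\textstyle\bigwedge^d}\Lambda_\theta\to{\textstyle\bigwedge^d}\Lambda_{p\theta}
\]
is integral, and modulo $p$ it carries the line $\bigwedge^dW$ onto the line $\bigwedge^dW'$.

We may repeat this step indefinitely, starting from any transverse $W$. The composite of these integral maps around $O$ is therefore not nilpotent modulo $p$, so its least slope is $0$. Thus the $d$ smallest slopes of $F^n$ on $\Lambda_\theta$ have sum $\sum_{\theta'\in O}(d-e(\theta'))_+$. Taking differences in $d$, we find that $O$ contributes to $NP(Y)$ the slopes
\[
\frac1n\#\{\theta'\in O:e(\theta')<d\}\qquad(1\le d\le R),
\]
each with multiplicity $n$. The Newton polygon is constant on a dense open subset of $S$ \cite[\S2.3]{Katz79}. Let $C$ be a closed fibre over that subset.

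Let $e_1\le\dots\le e_n$ be the values of $e$ on $O$, and let $(i-1)/n<s<i/n$. The $d$-th slope above is at most $s$ exactly when $d\le e_i$. So $O$ contributes $n(e_i-R/2)$ to the number $M_C(s)=\#\{\text{slopes}\le s\}-g$. By \eqref{eq:CW} this contribution is $nQ_\theta\varphi(s)$. Summing over the orbits gives $M_C=mT\varphi$.
\end{proof}

\subsection{Reaching every genus}
As in \cite{KM}, we use the genus of the base to adjust the genus of the cover.

\begin{lemma}\label{lem:genus}
Let $\varphi=\sum_{i=1}^N\sigma_{a_i}$ with $a_i\in A_j$. If $g\ge m(N/2+\ell j+1)$, there is a curve $C$ of genus $g$ with $\|M_C-mT\varphi\|_1\le m/2$.
\end{lemma}

\begin{proof}
Append $-\sum a_i$ to the list and discard all zeros. This changes $\varphi$ by at most $\frac12$ pointwise. For $0\le i<j$, appending a pair $a,-a$ of order $\ell^{j-i}$ leaves $\varphi$ unchanged and adds $m-\ell^i$ to the integer $B=\frac12\sum(m-m/\operatorname{ord}a)$, where the sum runs over the list.

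Append one pair of order $m$. Using base-$\ell$ digits, append at most $\ell-1$ further pairs for each $i$ so that $B\equiv g-1\bmod m$. Then
\[
B\le m\bigl(\tfrac{N+1}2+1+(\ell-1)j\bigr)\le g-1,
\]
so \eqref{eq:RH} holds with some $h\ge1$. Apply Proposition \ref{prop:generic} and \eqref{eq:contract}.
\end{proof}

\begin{proposition}\label{prop:real}
Suppose that $\varphi$ has an expansion of level $j$ and length at most $L$. If $g\ge mL/2+2m^2$, there is a curve $C$ of genus $g$ with $\|M_C-mT\varphi\|_1\le m^{3/2}$.
\end{proposition}

\begin{proof}
Round the coefficients $c_a$ independently at random to neighbouring integers $n_a$ with expectation $c_a$, and put $\psi=\sum n_a\sigma_a$. Each $n_a$ has variance at most $\frac14$, and $|\sigma_a|\le\frac12$. So the expectation of $\|\psi-\varphi\|_2^2$ is at most $m/16$, and some choice has $\|\psi-\varphi\|_1\le\sqrt m/4$.

Since $-\sigma_a=\sigma_{-a}$, the function $\psi$ is a sum of $N\le L+m$ functions $\sigma_a$. We have $m/2+\ell j+1\le2m$, so Lemma \ref{lem:genus} applies to $\psi$. By \eqref{eq:contract}, the total error is at most $m/2+m^{3/2}/4$.
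\end{proof}

\section{Short expansions in sawtooth functions}\label{s:saw}

\subsection{From sines to sawtooth functions}
Let $E_i$ denote averaging over the classes modulo $\ell^i$, and put $\Delta_i=E_i-E_{i-1}$. It is classical that the sawtooth functions span the odd functions on $\Z/\ell^i\Z$, because $L(1,\chi)\ne0$; compare the computation of the index of the Stickelberger ideal in \cite[\S6.4]{Wash}. We need a quantitative form.

\begin{lemma}\label{lem:invert}
Let $\varphi\in L^2(\Z_\ell)$ be real and odd, and let $i\ge1$. Then $\Delta_i\varphi$ has an expansion of level $i$ and length $O(i\,\ell^{i/2}\|\Delta_i\varphi\|_2)$.
\end{lemma}

\begin{proof}
Put $q=\ell^i$, and let $b$ run over $(\Z/q\Z)^\times$. The function $\Delta_i\varphi$ is odd and involves only additive characters of exact order $q$. Hence
\[
\Delta_i\varphi(\theta)=\sum_bw(b)\sin(2\pi b\theta/q),\qquad w\text{ odd},\qquad\sum_bw(b)^2=\|\Delta_i\varphi\|_2^2 .
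\]
Define $\tau_a=\sigma_a-\ell^{-1}\sigma_{\ell a}$. The series $-\pi^{-1}\sum_{n\ge1}\sin(2\pi nx)/n$ converges to $\saw x$ for every $x$, so
\[
\tau_a(\theta)=-\frac1\pi\sum_{\ell\nmid n}\frac{\sin(2\pi na\theta)}n .
\]
For an odd Dirichlet character $\chi$ modulo $q$, this gives
\[
\sum_b\chi(b)\tau_{b/q}(\theta)=-\frac{L(1,\bar\chi)}\pi\sum_b\chi(b)\sin(2\pi b\theta/q).
\]
Write $w=\sum w_\chi\chi$, with $\chi$ odd, and set $c=-\pi\sum w_\chi\chi/L(1,\bar\chi)$. Then $\Delta_i\varphi=\sum_bc(b)\tau_{b/q}$, and we may replace $c$ by its real part.

For non-real $\chi$ one has $|L(1,\chi)|^{-1}\ll\log q$ \cite[Theorems 11.3 and 11.4]{MV}. The only real nonprincipal character modulo $q$ is the Legendre symbol modulo $\ell$, and its $L$-value is a nonzero constant. By orthogonality, $\sum|c(b)|^2\ll i^2\sum w(b)^2$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Ordering the Frobenius orbits}
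Write $U=\Z_\ell^\times$.

\begin{definition}
A \emph{ruler} is a map $v:U\to[0,1]$ with the following properties.
\begin{enumerate}
\item We have $v(-\theta)=1-v(\theta)$.
\item For every $\theta\in U$, the function $\gamma\mapsto v(\gamma\theta)$ on $\Gamma$ is uniformly distributed in $[0,1]$.
\item For $i\ge\kappa$, each class modulo $\ell^i$ is mapped onto an interval of length at most $\ell^{\kappa-i}$. Distinct classes inside one class modulo $\ell^\kappa$ give intervals with disjoint interiors.
\end{enumerate}
For a bounded Borel function $f$ on $[0,1]$ with $f(1-s)=-f(s)$, let $f^v$ be the odd function equal to $\frac\ell{\ell-1}f\circ v$ on $U$ and to $0$ on $\ell\Z_\ell$.
\end{definition}

If $f$ is nondecreasing, then by (2) the function $Q_\theta f^v$ is $\frac{\ell}{\ell-1}f$ for $\theta\in U$ and $0$ otherwise. Thus
\begin{equation}\label{eq:T}
T(f^v)=f\quad\text{almost everywhere, for nondecreasing }f.
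\end{equation}
Put $f_0(s)=s-\frac12$.

\begin{lemma}\label{lem:ruler}
There is a ruler $u$ such that $f_0^u$ has an expansion of length at most $2\ell^2/(\ell-1)^2$. If $p$ is a primitive root modulo $\ell$, there is a ruler $v$ such that $f_0^v$ has an expansion of length at most $\ell^2(\ell+1)/(\ell-1)^3$.
\end{lemma}

\begin{proof}
Write $\theta\in U$ as $\sum_{i\ge0}\theta_i\ell^i$ with $0\le\theta_i<\ell$, and define
\[
u(\theta)=\sum_{i\ge\kappa}\theta_i\ell^{\kappa-1-i},\qquad v(\theta)=\frac{\theta_0-1+u(\theta)}{\ell-1}.
\]
The digits of $-\theta$ are $\ell-\theta_0$ and, for $i\ge1$, $\ell-1-\theta_i$. This gives (1) for both maps, and (3) is immediate. An orbit $\Gamma\theta$ is a union of classes modulo $\ell^\kappa$, and $u$ is uniformly distributed on each such class. This gives (2) for $u$. If $p$ is a primitive root modulo $\ell$, then on each orbit $\theta_0$ is uniform in $\{1,\dots,\ell-1\}$ and independent of $u$. This gives (2) for $v$.

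For $\theta\in U$ and $i\ge1$ we have $\theta_i-\frac{\ell-1}2=\ell\,\tau_{\ell^{-i-1}}(\theta)$. Hence
\[
u-\tfrac12=\sum_{i\ge\kappa}\ell^{\kappa-i}\tau_{\ell^{-i-1}}\quad\text{on }U.
\]
The relation $\sum_{b\in A_1}\saw{x+b}=\saw{\ell x}$ shows that
\[
\mathbf 1_U\,\tau_a=\sigma_a-\frac1\ell\sum_{b\in A_1}\sigma_{a+b},
\]
an expansion of length at most $2$. So $\mathbf 1_U(u-\frac12)$ has an expansion of length at most $2\ell/(\ell-1)$. Finally,
\[
(\ell-1)\,\mathbf 1_U\bigl(v-\tfrac12\bigr)=\ell\,\sigma_{1/\ell}+\mathbf 1_U\bigl(u-\tfrac12\bigr).
\]
Including the factor $\ell/(\ell-1)$ in the definitions of $f_0^u$ and $f_0^v$ gives the two bounds.
\end{proof}

The next estimate follows the proofs of the theorems of Bernstein and Zygmund on absolutely convergent Fourier series \cite[Chapter VI, \S3]{Zyg}.

\begin{lemma}\label{lem:BV}
Let $v$ be a ruler. Suppose that $f(1-s)=-f(s)$ and that $f$ has total variation at most $B$. Let $\omega_n$ be the supremum of the oscillations of $f$ on intervals of length at most $\ell^{-n}$.
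\begin{enumerate}
\item[(a)] For $1\le i\le\kappa$, the function $\Delta_if^v$ has an expansion of level $i$ and length $O(\sqrt{B\omega_0})$.
\item[(b)] For $i=\kappa+1+n$ with $n\ge0$, it has an expansion of level $i$ and length $O((n+1)\sqrt{B\omega_n})$.
\item[(c)] For $j\ge1$ we have $E_jf^v=\sum_{i=1}^j\Delta_if^v$ and $\|f^v-E_jf^v\|_1\ll B\ell^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f^v$ is odd, $E_0f^v=0$. Since $f(\frac12)=0$, we have $|f|\le\omega_0\le B$. With Lemma \ref{lem:invert}, this proves (a), and it proves (c) for $j<\kappa$.

By property (3), the oscillations of $f\circ v$ on the classes modulo $\ell^{\kappa+n}$ in $U$ are each at most $\omega_n$, and their sum is at most $\ell^\kappa B$. Therefore
\[
\|f^v-E_{\kappa+n}f^v\|_1\ll B\ell^{-n},\qquad\|f^v-E_{\kappa+n}f^v\|_2^2\ll B\omega_n\ell^{-n}.
\]
The first bound completes (c). The function $\Delta_{\kappa+n+1}f^v$ is an orthogonal projection of $f^v-E_{\kappa+n}f^v$, so the second bound and Lemma \ref{lem:invert} give (b).
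\end{proof}

\section{Letting the degree tend to infinity slowly}\label{s:slow}

\begin{proposition}\label{prop:limit}
If $\varphi$ has an expansion of length $L<1$, there is a full family with $M_{C_g}/2g\to T\varphi$ in $L^1$.
\end{proposition}

\begin{proof}
Choose $j=j(g)\to\infty$ with $m^2=o(g)$. Let $\varphi_j$ be the part of the expansion indexed by $A_j$, so that $\varphi_j\to\varphi$ uniformly. For large $g$ we have $g\ge gL+2m^2$. Proposition \ref{prop:real}, applied to $(2g/m)\varphi_j$, gives a curve $C_g$ with $\|M_{C_g}-2gT\varphi_j\|_1\le m^{3/2}=o(g)$. Now use \eqref{eq:contract}, and choose the finitely many remaining curves arbitrarily.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
The two bounds in Lemma \ref{lem:ruler} tend to $2$ and $1$ as $\ell\to\infty$. Under our hypotheses we can therefore fix $\ell$ and a ruler $v$ for which $f_0^v$ has an expansion of length $L_0$ with $t_0L_0<1$.

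Let $\nu$ satisfy \eqref{eq:holder}, and put $f=M_\nu-tf_0$. Then $f$ is continuous, has total variation at most $2$, and satisfies $\omega_n\le c\ell^{-\alpha n}$. Since $f^v$ is continuous, $E_jf^v\to f^v$ uniformly. By Lemma \ref{lem:BV}, $f^v$ has an expansion of length
\[
\ll\sqrt c\,\sum_{n\ge0}(n+1)\ell^{-\alpha n/2}\ll_\alpha\sqrt c .
\]
If $c$ is small enough in terms of $p,\alpha,t_0$, then $M_\nu^v=tf_0^v+f^v$ has an expansion of length less than $1$. By \eqref{eq:T} we have $T(M_\nu^v)=M_\nu$. Proposition \ref{prop:limit} now shows that $\nu$ is a limit law.
\end{proof}

\begin{remark}\label{rem:atom}
Proposition \ref{prop:limit} cannot produce an atom at an irrational point. Indeed, a function with an expansion is continuous. So $Q_\theta\varphi$ can jump only at the measure of an open and closed subset of $\Gamma$, which is a rational number.
\end{remark}

\section{Letting the degree grow like a power of the genus}\label{s:fast}

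In this section $\ell$ is the least odd prime different from $p$, so implied constants depend only on $p$.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Fix a ruler $v$ and put $f=M_\xi$. This function is nondecreasing and has total variation $2r$. By Lemma \ref{lem:BV}, there is a constant $c_1>0$ such that $E_jf^v$ has an expansion of level $j$ and length at most $c_1j^2r$ for every $j\ge1$. Consider the conditions
\begin{equation}\label{eq:j}
c_1j^2r\le g,\qquad\ell^j\le\tfrac12r^{2/5}.
\end{equation}
If $j=1$ does not satisfy them, then $g/r$ or $r$ is bounded, and the claimed upper bound is $\gg r$. An ordinary curve then suffices, since $\|M_\xi\|_1\le r$.

Otherwise take the largest $j$ satisfying \eqref{eq:j}, and let $\varphi=E_jf^v/m$. We have $c_1j^2r/2+2m^2\le g$, so Proposition \ref{prop:real} gives a curve $C$ of genus $g$ with $\|M_C-T(E_jf^v)\|_1\le m^{3/2}$. By \eqref{eq:contract}, \eqref{eq:T} and Lemma \ref{lem:BV}(c),
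\[
\|M_C-M_\xi\|_1\ll m^{3/2}+r/m .
\]
Here $m^{3/2}\le r^{3/5}$. Since $j+1$ violates \eqref{eq:j}, we have $1/m\ll r^{-2/5}+\ell^{-\sqrt{g/(c_1r)}}$. The theorem follows from \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
We first show that
\begin{equation}\label{eq:uniform}
\|T\sigma_{1/m}-f_0\|_1\le(j+1)\ell^\kappa/m .
\end{equation}
For $0\le i\le j$, the set of $\theta$ for which $\theta/m\in A_j$ has order $\ell^i$ has measure at most $\ell^i/m$. Suppose that $i>\kappa$. The orbit of $\theta/m$ under $\Gamma$ is then stable under translation by $A_{i-\kappa}$ and is disjoint from $A_{i-\kappa}$. So it has equally many points in each of the $\ell^{i-\kappa}$ arcs into which $A_{i-\kappa}$ cuts $\R/\Z$. It follows that $|Q_\theta\sigma_{1/m}-f_0|\le\ell^{\kappa-i}$, and this bound is trivial for $i\le\kappa$. Summing over $i$ proves \eqref{eq:uniform}.

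We may assume that $g$ is large. Choose $j$ with $\sqrt g/\ell<m\le\sqrt g$, and put $N=\lfloor2g/m\rfloor-2\ell j-2$. Apply Lemma \ref{lem:genus} to $N\sigma_{1/m}$. The resulting curve satisfies
\[
\|M_{C_g}-2gf_0\|_1\le\frac m2+N(j+1)\ell^\kappa+|2g-mN|\ll\sqrt g\,\log g .
\]
Now apply \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
We use Sinai's method \cite{Sinai}. For rational $\lambda\in[0,\frac12)$, let $d_\lambda$ be the denominator of $\lambda$, and put $d_{1/2}=1$. Symmetric Newton polygons of genus $g$ correspond to families of integers $n_\lambda\ge0$ with $\sum n_\lambda d_\lambda=g$. Here a slope $\lambda<\frac12$ has multiplicity $n_\lambda d_\lambda$. For an interval $I\subset[0,\frac12]$, put $Z_I=\sum_{\lambda\in I}n_\lambda d_\lambda$. By Theorem \ref{thm:par} and \eqref{eq:compare}, it suffices to show, for each fixed $I$, that $Z_I/g\to2|I|$ in probability for a uniformly chosen polygon.

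For small $\beta>0$, take the $n_\lambda$ to be independent, with $\Pr(n_\lambda=n)$ proportional to $e^{-\beta nd_\lambda}$. Put $Z=Z_{[0,1/2]}$. Conditioning on $Z=g$ gives the uniform distribution on polygons of genus $g$.

The number of $\lambda\in I$ with $d_\lambda=d$ is $\phi(d)|I|+O(\sqrt d)$, where $\phi$ is Euler's function. Each such $\lambda$ contributes $d/(e^{\beta d}-1)$ to the expectation of $Z_I$. Hence
\[
\mathbb EZ\asymp\beta^{-3},\qquad\mathbb EZ_I=2|I|\,\mathbb EZ+O(\beta^{-5/2}).
\]
For $|y|\le\beta/2$, the second derivative of $\log\mathbb Ee^{yZ_I}$ is at most
\[
\sum_{d\ge1}\frac{2d^3e^{-\beta d/2}}{(1-e^{-\beta d/2})^2}\ll\beta^{-4}.
\]
Choose $\beta$ so that $Z'=Z-n_0$ has expectation $g-g^{3/4}$. Then $\beta\asymp g^{-1/3}$ and $\mathbb EZ\sim g$. For fixed $\delta>0$ and large $g$, Chernoff's inequality gives
\begin{equation}\label{eq:tail}
\Pr\bigl(\bigl|Z_I-2|I|g\bigr|>\delta g\bigr)\le2\exp(-c_\delta g^{2/3})
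\end{equation}
with $c_\delta>0$.

The variance of $Z'$ is $O(g^{4/3})$, so $0\le g-Z'\le2g^{3/4}$ with probability at least $\frac12$. As $n_0$ is independent of $Z'$,
\[
\Pr(Z=g)\ge\tfrac12(1-e^{-\beta})e^{-2\beta g^{3/4}}\ge\exp(-O(g^{5/12})).
\]
So the probability in \eqref{eq:tail} still tends to zero after conditioning on $Z=g$.
\end{proof}

The limit laws of Theorem \ref{thm:open} all have positive mass at $0$ and $1$, and Remark \ref{rem:atom} describes another restriction on our construction. We do not know whether either restriction reflects a property of curves.

\begin{question}
Is every symmetric probability density on $[0,1]$ that is uniformly close enough to $1$ a limit law?
\end{question}

\begin{question}
Can a limit law have an atom at an irrational point?
\end{question}

\noindent A negative answer to either question would show that some symmetric Newton polygon occurs for no curve in characteristic $p$.

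\end{document}
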